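# Finite-dimensional representations of quantum symmetric pairs and finite W-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B\subset U_q(\mathfrak g)$ be a quantum symmetric pair coideal subalgebra of finite type, with $q$ generic. We determine the category of all finite-dimensional $B$-modules, in every type and with no weight or integrability hypothesis. It is a direct sum of categories of finite-dimensional modules over finite W-algebras, which we list. One summand gives the deformations of $\mathfrak k$-modules, and the others account for all "nonclassical" modules. As a consequence, complete reducibility can fail even when $\mathfrak k$ is semisimple.

## 1. Introduction

### 1.1. The problem and previous results

Letzter [Le02] and Kolb [Ko] developed the structure theory of the coideal subalgebras $B\subset U_q(\mathfrak g)$ that quantize $U(\mathfrak k)$, where $\mathfrak k=\mathfrak g^\theta$. The classification of finite-dimensional $B$-modules has remained open even for finite-dimensional $\mathfrak g$; see [Le19, Wa, Sch]. The best previous results are the following.

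- Iorgov and Klimyk [IK] classified the simple modules for $(\mathfrak{sl}_n,\mathfrak{so}_n)$. These include nonclassical modules with no limit at $q=1$.
- Molev [Mo] treated $(\mathfrak{sl}_{2n},\mathfrak{sp}_{2n})$, and Kolb and Stephens [KS] treated $(\mathfrak{so}_{2n},\mathfrak{so}_{2n-1})$.
- Watanabe [Wa] classified the simple "classical weight" modules in several types. Type AIII has been studied further in small rank [SW] and in the quasi-split case [LW].
- For arbitrary type, Letzter [Le19] constructed Cartan subalgebras and Schlösser [Sch] classified the one-dimensional modules.

We treat all types and all dimensions at once.

### 1.2. Notation

We work over the algebraically closed field $\mathbb F=\bigcup_m\mathbb C((\hbar^{1/m}))$, with $q=\exp(\hbar/2)$. It has an absolute value with $|\hbar|<1$ and valuation ring $\mathbb O$. The pair $(\mathbb F,q)$ is abstractly isomorphic to $(\overline{\mathbb C(q)},q)$, and to $(\mathbb C,q_0)$ for any transcendental $q_0$. So those settings are covered too.

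We use the conventions of [Ko]. Let $\mathfrak g$ be a complex simple Lie algebra and $(X,\tau)$ an admissible pair with $X\ne I$. Put $\theta=\theta(X,\tau)$, $\Theta=-w_X\tau$ and $I_{ns}=\{i:\Theta\alpha_i=-\alpha_i\}$. The algebra $B_c$ is generated by $E_j,F_j$ $(j\in X)$, by $K_\beta$ $(\beta\in Q^\Theta)$, and by
$$B_i=F_i+c_i\,\theta_q(F_iK_i)K_i^{-1}\qquad(i\notin X).$$
Put $B_j=F_j$ for $j\in X$, and $\hat B_i=(q_i-q_i^{-1})B_i$. Up to algebra isomorphism the parameters do not matter (Lemma 3.2), so we let $B$ be the algebra with all $c_i=1$. The symbol $\operatorname{Rep}$ denotes the category of all finite-dimensional modules over $\mathbb F$.

A **label** is a pair $z=(\kappa,s)$, where $\kappa:Q^\Theta\to\mathbb C^\times\hbar^{\mathbb Q}$ is a homomorphism and $s_i\in\mathbb C\cup\mathbb C^\times\hbar^{\mathbb Q_{<0}}$ for $i\in I_{ns}$, subject to two conditions.

- **(Z1)** $\kappa(\alpha_j)^2=1$ for $j\in X$, and $\kappa(\alpha_i-\alpha_{\tau i})^2=1$ whenever $(\alpha_i,\Theta\alpha_i)=0$.
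- **(Z2)** $s_j(s_i^2-4)=0$ for $i,j\in I_{ns}$ with $a_{ij}$ odd.

A label is **constant** if all its values lie in $\mathbb C$. Let $\operatorname{Rep}_zB$ consist of the modules on which

- every eigenvalue $y$ of $K_\beta$ satisfies $|y-\kappa(\beta)|<|\kappa(\beta)|$, and
- every eigenvalue $y$ of $\hat B_i$, for $i\in I_{ns}$, satisfies $|y-s_i|<\max(1,|s_i|)$.

For a nilpotent element $e$ of a reductive Lie algebra $\mathfrak l$, let $W(\mathfrak l,e)$ be the finite W-algebra [Pr, GG]. Thus $W(\mathfrak l,0)=U(\mathfrak l)$. Let $\operatorname{Rep}^\circ W(\mathfrak l,e)$ consist of the modules whose composition factors have infinitesimal characters $\lambda$ with $|\hbar\lambda|<1$. It contains all modules defined over $\mathbb C$.

### 1.3. The main theorem

In §5 we attach to each constant label an explicit automorphism $\gamma_z$ of $\mathfrak g$. Write its Jordan decomposition as $\gamma_z=\sigma\exp(-\operatorname{ad}e_z)$, and put $\mathfrak l_z=\mathfrak g^\sigma$.

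Nonconstant labels exist only for Hermitian pairs and for split $B_n$. For them $e_z=0$, and $\mathfrak l_z$ is $\mathfrak k$ or $\mathfrak{gl}_n$ respectively.

> **Theorem A.**
> 1. $\operatorname{Rep}B=\bigoplus_z\operatorname{Rep}_zB$, the sum being over all labels.
> 2. For each label there is an equivalence $\operatorname{Rep}_zB\simeq\operatorname{Rep}^\circ W(\mathfrak l_z,e_z)$ which is the identity on underlying vector spaces.
> 3. If $(\mathfrak g,\mathfrak k)$ is neither Hermitian nor split of type $B_n$, there are finitely many labels, and
> $$\operatorname{Rep}B\simeq\bigoplus_z\operatorname{Rep}W(\mathfrak l_z,e_z).$$

In case 3 there are $2^{\operatorname{rank}Q^\Theta}$ choices of $\kappa$, and the choice does not affect $(\mathfrak l_z,e_z)$. For $s=0$ the pair is $(\mathfrak k,0)$. In types AII, BII, DII, CII, EIV and FII there is no other $s$. The remaining cases are as follows (§9).

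| $(\mathfrak g,\mathfrak k)$ | number of $s\neq0$ | $(\mathfrak l_z,e_z)$ |
|---|---|---|
| $(\mathfrak{sl}_n,\mathfrak{so}_n)$, $n\ge3$ odd | $2^{n-1}$ | $(\mathfrak{sp}_{n-1},0)$ |
| $(\mathfrak{sl}_n,\mathfrak{so}_n)$, $n\ge4$ even | $2^{n-1}$ | $(\mathfrak{sp}_n,\text{minimal})$ |
| $(\mathfrak{so}_{a+b},\mathfrak{so}_a\oplus\mathfrak{so}_b)$, $a$ even | $2^{a-1+\delta_{ab}}$ | $(\mathfrak{so}_{a+b},(3,2^{a-2},1^{b-a+1}))$ |
| $(\mathfrak{so}_{a+b},\mathfrak{so}_a\oplus\mathfrak{so}_b)$, $a$ odd | $2^{a-1+\delta_{ab}}$ | $(\mathfrak{so}_{a+b-1},(2^{a-1},1^{b-a+1}))$ |
| EI | 64 | $(F_4,A_1)$ |
| EII | 4 | $(E_6,3A_1)$ |
| EV | 128 | $(E_7,4A_1)$ |
| EVI | 4 | $(E_7,(3A_1)')$ |
| EVIII | 256 | $(E_8,4A_1)$ |
| EIX | 4 | $(E_8,3A_1)$ |
| FI | 4 and 16 | $(F_4,A_1+\tilde A_1)$ and $(\mathfrak{so}_9,\text{minimal})$ |
| G | 4 | $(G_2,\tilde A_1)$ |

Here $3\le a\le b$ and $b\ne a+1$. In the types excluded from case 3, the pairs that occur besides $(\mathfrak k,0)$ are these.

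- **Hermitian pairs:** $(\mathfrak g,e)$ with $e$ Richardson for the Levi subalgebra $\mathfrak k$. For $(\mathfrak{sp}_{2n},\mathfrak{gl}_n)$ there is also $(\mathfrak{sp}_{2\lceil n/2\rceil}\oplus\mathfrak{sp}_{2\lfloor n/2\rfloor},(\text{minimal},0))$.
- **Split $B_n$:** $(\mathfrak{gl}_n,0)$, and $(\mathfrak{so}_{2n+1},e)$ and $(\mathfrak{so}_{2n},e)$ with $e$ Richardson for $\mathfrak{gl}_n$.

By [Lo11], the finite-dimensional simple $W(\mathfrak l,e)$-modules, taken up to the component group of the centralizer of $e$, correspond bijectively to the primitive ideals of $U(\mathfrak l)$ whose associated variety is the orbit closure of $e$. So Theorem A reduces the simple $B$-modules to classical Lie theory. For example, for split $E_8$,
$$\operatorname{Rep}B\simeq\operatorname{Rep}\mathfrak{so}_{16}\ \oplus\ \big(\operatorname{Rep}W(E_8,4A_1)\big)^{\oplus256}.$$

The theorem also determines extensions. For minimal $e$, Petukhov [Pe] proved that $\operatorname{Rep}W(\mathfrak l,e)$ is semisimple if $\mathfrak l$ is not simply laced. He also proved that in types $D$ and $E$ its regular block is the module category of a zigzag algebra. Together with Weyl's theorem and the table, this gives the following.

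> **Corollary.** All finite-dimensional $B$-modules are completely reducible in types AI $(n\ge3)$, AII, BII, DII, CII, EI, EIV and FII. For $(\mathfrak{so}_{b+3},\mathfrak{so}_3\oplus\mathfrak{so}_b)$ with $b\ge5$, complete reducibility holds if and only if $b$ is odd.

### 1.4. Method

We show that every indecomposable module has a lattice over a suitable integral form of $B$, and is supported at a zero of the Poisson structure at $q=1$. We then identify the completion of the form at that point with a completed W-algebra. The key step is a rigidity theorem for coactions of Drinfeld's quasi-Hopf algebra (Theorem 6.1).

For specializable parameters, the Poisson limit of $B$ was identified by Song [So], and it was related to twisted conjugacy classes in [SZ]. The comparison of $B$ with a cyclotomic KZ equation at the classical point appears in [DNTY].

## 2. Lattices

Let $R=\mathbb C[[\varpi]]$ with $\varpi=\hbar^{1/m}$ and $m$ even. We enlarge $m$ whenever necessary. A bar denotes reduction modulo $\varpi$.

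Let $\mathcal A$ be a finitely generated flat $R$-algebra with $[\mathcal A,\mathcal A]\subset\eta\mathcal A$, where $0\ne\eta\in\varpi R$. The bracket $\{a,b\}=[a,b]/\eta$ makes $\bar{\mathcal A}$ a Poisson algebra. A **zero** is a $\mathbb C$-point of $\operatorname{Spec}\bar{\mathcal A}$ at which all brackets vanish.

A finite-dimensional module $M$ over $\mathcal A\otimes_R\mathbb F$ is **bounded** if it has a basis in which $\mathcal A$ acts by matrices over $R$, after enlarging $R$. It is **supported at $x$** if, in addition, all eigenvalues of each $a\in\mathcal A$ reduce to $a(x)$.

**Lemma 2.1.**

(a) $M$ is bounded if and only if its composition factors are. This holds if and only if all words of length at most $2^{\dim M}$ in a given finite generating set have trace in $\mathbb O$.

(b) A bounded module is a direct sum of modules supported at zeros.

(c) The modules supported at $x$ are exactly the bounded modules over the completion $\mathcal A^\wedge_x$.

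*Proof.* (a) Suppose these traces lie in $\mathbb O$. The traces of all words are polynomials in them over $\mathbb Q$ [Pro]. By Newton's identities, every element of $\mathcal A$ has its eigenvalues in $\mathbb O$. Hence it has integral trace on each composition factor.

On a simple factor the image of $\mathcal A$ spans the full matrix algebra. Since the trace form is nondegenerate, this image is a finite $R$-module, so the factor is bounded. An extension of bounded modules is bounded: rescale the basis of the submodule. The remaining implication is clear.

(b) The image $E$ of $\mathcal A$ is a finite $R$-algebra, and $E/\varpi E$ is commutative. Lift the primitive idempotents of $E/\varpi E$. Each lift $\epsilon$ satisfies $\epsilon E(1-\epsilon)=\varpi\,\epsilon E(1-\epsilon)$, and likewise with the factors reversed. So $\epsilon$ is central by Nakayama's lemma. This decomposes $M$ by support. If $M\neq0$ is supported at $x$, then $\operatorname{tr}\{a,b\}=0$ reduces to $\dim M\cdot\{a,b\}(x)=0$.

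(c) If $M$ is supported at $x$, then $E$ is a complete local algebra, so the action extends. Conversely, an $R$-algebra map from the local algebra $\mathcal A^\wedge_x$ to a finite $R$-algebra is continuous, and $\mathcal A$ is dense. ∎

## 3. Characters and rescaling

In §§3–4, the *weight* of an element of $B_c$ is its weight for conjugation by the $K_\beta$, $\beta\in Q^\Theta$. The generators of weight zero are the $K_\beta$ and the $B_i$ with $i\in I_{ns}$. By the proof of [Ko, Prop. 5.2], for $i\notin X$,
$$\Delta(B_i)=B_i\otimes K_i^{-1}+1\otimes F_i+c_iK_{-\alpha_i-\Theta\alpha_i}\otimes\theta_q(F_iK_i)K_i^{-1}+\cdots,\tag{3.1}$$
where the omitted terms have a first factor of nonzero weight in $B_c$.

The next lemma is also contained in [Sch].

**Lemma 3.1.** Let $\kappa:Q^\Theta\to\mathbb F^\times$ and $s\in\mathbb F^{I_{ns}}$ satisfy (Z1) and (Z2). Then $B$ has a character $\chi_{\kappa,s}$ with $K_\beta\mapsto\kappa(\beta)$ and $\hat B_i\mapsto\frac12(1+q_i)s_i$ for $i\in I_{ns}$, which vanishes on the other generators.

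*Proof.* We use the presentation [Ko, Thm. 7.1]. Only relations of weight zero need checking. The relation for $[E_j,F_j]$ holds by (Z1).

The Serre relation for $(i,j)$ has weight zero only if $(1-a_{ij})\alpha_i+\alpha_j$ is $\tau$-invariant and orthogonal to $X$. For $i\in X$ the relation has no lower terms and holds trivially. For $i\notin X$ and $j\in X$, the conditions force $\tau i=i$ and $a_{ij}=a_{ji}=-1$, with neither node adjacent to $X\setminus\{j\}$. Then $\alpha_i(\rho_X^\vee)=-\frac12$, contrary to admissibility.

For $i,j\notin X$ there are two possibilities.

- We have $j=\tau i$ and $(\alpha_i,\Theta\alpha_i)=0$. Then $B_i,B_j,K_iK_j^{-1}$ satisfy the relations of $U_{q_i}(\mathfrak{sl}_2)$ up to scalars, and (Z1) applies.
- We have $i,j\in I_{ns}$. On commuting variables the relation ([Ko, Thm. 7.4], [CLW]) is trivial for even $a_{ij}$. For $a_{ij}=-1$ it reads $B_j\big((2-[2]_{q_i})B_i^2+q_i\big)=0$. For $a_{ij}=-3$ the left side is multiplied by $(2-q_i^3-q_i^{-3})B_i^2+q_i[3]_{q_i}^2$. So the relation follows from $\hat B_j(\hat B_i^2-(1+q_i)^2)=0$, which is (Z2). ∎

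**Lemma 3.2** (cf. [Wa]). Let $u\in(\mathbb F^\times)^{I\setminus X}$, and let $\nu:Q^\Theta\to\mathbb F^\times$ satisfy (Z1). Put $c_i=u_iu_{\tau i}\,\nu(-\alpha_i-\Theta\alpha_i)$. There is an isomorphism $B_c\to B$ with $K_\beta\mapsto\nu(\beta)^{-1}K_\beta$ and $B_i\mapsto u_iB_i$.

*Proof.* By (3.1), the map $(\chi_{\nu,0}\otimes\mathrm{id})\Delta$ sends $K_\beta$ to $\nu(\beta)K_\beta$. It sends $B_i$ to the generator with parameter $\nu(-\alpha_i-\Theta\alpha_i)$. It therefore takes the basis of [Ko, Prop. 6.2] to a basis. Compose with the automorphism $E_i\mapsto u_iE_i$, $F_i\mapsto u_i^{-1}F_i$ $(i\notin X)$, and invert. ∎

Every allowed $c$ arises in this way. The relations of the nonstandard algebras do not involve the second family of parameters [Ko, Thm. 7.1], so those algebras are also isomorphic to $B$.

Call $i\notin X$ **free** in either of the following cases:

- $\tau i\ne i$ and $(\alpha_i,\Theta\alpha_i)\neq0$;
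- $i\in I_{ns}$, and every edge from $i$ to another node of $I_{ns}$ is a double edge.

Inspection of the Satake diagrams [Ar] gives the following.

**(F)** Free nodes exist exactly for the Hermitian pairs and for split $B_n$. They form one $\tau$-orbit, except in split $B_2$, where both nodes are free. Deleting a free node gives a Levi subalgebra isomorphic to $\mathfrak k$ or to $\mathfrak{gl}_n$ respectively. In both cases its dimension is $\dim\mathfrak k$.

By (Z2), a node with $s_i\notin\{0,\pm2\}$ is free, and two adjacent nodes cannot both have $|s_i|>1$. The lattice $Q^\Theta$ is generated by the $\alpha_j$ $(j\in X)$ and the $\alpha_i-\alpha_{\tau i}$. So if there is no free node, there are finitely many labels, all constant.

## 4. Integral forms and the decomposition

Let $\mathcal U$ be the $R$-span of the PBW monomials in $\hat E_\alpha,K_\mu,\hat F_\alpha$. Here a hat means multiplication of Lusztig's root vector by $q_\alpha-q_\alpha^{-1}$. We use the following facts from [DP].

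- $\mathcal U$ is a Hopf subalgebra stable under the braid group, and $[\mathcal U,\mathcal U]\subset\hbar\,\mathcal U$.
- $\bar{\mathcal U}=\mathcal O(G^*)$ for a connected Poisson group $G^*$.
- The identification $T_1^*G^*=\mathfrak g$ sends $du$ to the classical limit of $(u-\varepsilon(u))/\hbar$.

A *bracket polynomial* is an expression built from $R$-linear combinations, products, and $\{\,,\}=[\,,]/\hbar$. The cotangent Lie algebra of $\bar{\mathcal U}^-$ at the origin is $\mathfrak n^-$, which is generated by the $f_i$. By Nakayama's lemma in each $Q$-degree, every $\hat F_\alpha$ is a homogeneous bracket polynomial in the $\hat F_i$. The same holds for $\hat E_\alpha$.

Suppose all $c_i\in R\setminus\{0\}$. We allow $\bar c_i=0$. Put $\mathcal B_c=B_c\cap\mathcal U$. Let $\hat B_\alpha$ be obtained by substituting $\hat B_i$ for $\hat F_i$ in the bracket polynomial for $\hat F_\alpha$.

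**Lemma 4.1.** The ordered monomials in $\hat E_\alpha$ $(\alpha\in\Phi_X^+)$, $K_\beta$ $(\beta\in Q^\Theta)$ and $\hat B_\alpha$ $(\alpha\in\Phi^+)$ form an $R$-basis of $\mathcal B_c$. The variety $\mathcal X_c=\operatorname{Spec}\bar{\mathcal B}_c$ is a Poisson homogeneous space of $G^*$, of dimension $\dim\mathfrak k$.

*Proof.* Filter $\mathcal U$ by the number of $F$'s. Then $\hat B_\alpha$ has leading term $\hat F_\alpha$. So the ordered monomials in all the $\hat E_\alpha,K_\mu,\hat B_\alpha$ form a basis of $\mathcal U$. Those listed lie in $B_c$. They span it over $\mathbb F$, by comparison of leading terms with [Ko, Prop. 6.2]. This proves the first claim.

It follows that $\bar{\mathcal B}_c$ is a partly Laurent polynomial ring in $\dim\mathfrak k$ variables, and that $G^*\to\mathcal X_c$ is a coordinate projection. It also follows that $\Delta\mathcal B_c\subset\mathcal B_c\otimes\mathcal U$. This gives a transitive Poisson action. ∎

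Let $x\in\mathcal X_c$ be a zero. Elements of nonzero weight vanish at $x$, as one sees by bracketing with $K_\beta$. Hence $x$ is determined by the values $K_\beta(x)$ and $\hat B_i(x)$, $i\in I_{ns}$.

The orbit map $G^*\to\mathcal X_c$ through $x$ is a Poisson submersion. It induces an injective Lie algebra map $\mu_x:T_x^*\mathcal X_c\to\mathfrak g$. By (3.1) and [Ko, Cor. 10.3], the image $\mathfrak k_x$ is generated by $\mathfrak g_X$, $\mathfrak h^\theta$ and the elements
$$b_i=f_i+\bar c_i\,K_{-\alpha_i-\Theta\alpha_i}(x)\,\theta(f_i)-\tfrac12\hat B_i(x)\,h_i\qquad(i\notin X).\tag{4.1}$$

Put $\mathfrak a=\mathfrak h^{-\theta}$, and let $\mathfrak u^\pm$ be the nilradicals of the parabolic subalgebras attached to $X$. Induction on height in (4.1) gives $\mathfrak k_x+\mathfrak b^+=\mathfrak g$. Since $\dim\mathfrak k_x=\dim\mathfrak k$, it follows that
$$\mathfrak g=\mathfrak k_x\oplus\mathfrak a\oplus\mathfrak u^+.\tag{4.2}$$

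**Lemma 4.2.** Let $i,j\in I_{ns}$ with $a_{ij}$ odd. If $\hat B_j(x)\ne0$, then $\hat B_i(x)^2=4\bar c_i$.

*Proof.* Otherwise $b_i=f_i-\bar c_ie_i-\frac12\hat B_i(x)h_i$ is semisimple. The element $-1$ of the $i$-th $SL_2$ then lies in $\exp(\mathbb Cb_i)$, so it preserves $\mathfrak k_x$. It fixes $h_j$ and negates $e_j$ and $f_j$. Applying it to $b_j$ gives $h_j\in\mathfrak k_x\cap\mathfrak a$, contrary to (4.2). ∎

**Lemma 4.3.** Let $M\in\operatorname{Rep}B_c$. Suppose all eigenvalues of the $K_\beta$ and of the $\hat B_i$, $i\in I_{ns}$, lie in $\mathbb O$. Then $M$ is bounded over $\mathcal B_c$.

*Proof.* Give $\hat B_i$ degree $1$ for $i\notin X$, and give $\hat E_j,\hat F_j,K_\beta$ degree $0$. This assigns degrees to the generators in Lemma 4.1.

Words of degree $0$ have trace in $\mathbb O$. Indeed, a simple subquotient of $M$ for the subalgebra they span has a highest weight vector on which the $K_\beta$ act by units. That vector generates a stable lattice.

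Suppose $M$ is not bounded. Choose $v$ with
$$|v|=\min_w|\operatorname{tr}w|^{-1/\deg w},$$
where $w$ runs over the words of positive degree and length at most $2^{\dim M}$. By Lemma 2.1(a), $|v|<1$.

Identify $B_{v^2c}$ with $B_c$ by multiplying the generators of degree $d$ by $v^d$. Then $M$ is bounded over $\mathcal B_{v^2c}$, and some word of positive degree has trace of absolute value $1$. This word is nonzero at some zero $x$ in the support of $M$. Since brackets vanish at $x$, some $\hat B_i$ with $i\notin X$ is nonzero at $x$. Necessarily $i\in I_{ns}$. The original $\hat B_i$ then has an eigenvalue of absolute value $|v|^{-1}>1$, a contradiction. ∎

Suppose we are given $\nu:Q^\Theta\to\hbar^{\mathbb Q}$ satisfying (Z1), and $u_i\in\hbar^{\mathbb Q_{\ge0}}$ for $i\in I_{ns}$. Choose the other $u_i\in\hbar^{\mathbb Q}$ so that the parameters of Lemma 3.2 satisfy $\max(|c_i|,|c_{\tau i}|)=1$ for $i\notin I_{ns}$. This makes $\mathcal B_c$ an integral form of $B$.

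The form **adapted to a label** $z$ is the one with $|\nu|=|\kappa|$ and $|u_i|^{-1}=\max(1,|s_i|)$. For constant $z$ it has all $c_i=1$. Otherwise, by §3, exactly one node $i$ has $\bar c_i=0$, and that node is free.

**Proposition 4.4.** We have $\operatorname{Rep}B=\bigoplus_z\operatorname{Rep}_zB$. Over the form adapted to $z$, the category $\operatorname{Rep}_zB$ consists of the modules supported at a single zero $x_z$.

*Proof.* Let $M$ be indecomposable. Each $K_\beta$ commutes with the generators up to powers of $q$, and $|q|=1$. So all its eigenvalues on $M$ have the same absolute value $|\nu(\beta)|$. By $U_q(\mathfrak{sl}_2)$-theory, the $K_\beta$ occurring in (Z1) have eigenvalues in $\pm q^{\mathbb Z}$.

For $i\in I_{ns}$, let $|u_i|^{-1}$ be the maximum of $1$ and the spectral radius of $\hat B_i$. By Lemmas 4.3 and 2.1, $M$ is supported at one zero $x$ of the resulting form. Moreover $\hat B_i(x)\ne0$ whenever $u_i\neq1$.

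Put $\kappa(\beta)=\nu(\beta)K_\beta(x)$ and $s_i=u_i^{-1}\hat B_i(x)$. Then (Z1) holds. If $s_j\neq0$ and $a_{ij}$ is odd, Lemma 4.2 gives $\hat B_i(x)^2=4\bar u_i^2$. This forces $u_i=1$ and $s_i^2=4$. So $z=(\kappa,s)$ is a label and $M\in\operatorname{Rep}_zB$. Distinct labels impose disjoint eigenvalue conditions, so the sum is direct.

Conversely, every module in $\operatorname{Rep}_zB$ is bounded over the adapted form, by Lemma 4.3. At each point of its support, the label prescribes the values of $K_\beta$ and $\hat B_i$. At most one zero has these values. There is one, because $\chi_z\in\operatorname{Rep}_zB$. ∎

This proves Theorem A(1). We write $A_z=(\mathcal B_c)^\wedge_{x_z}$ and $\mathfrak k_z=\mathfrak k_{x_z}$.

Let $F_\bullet W$ be the Kazhdan filtration of $W=W(\mathfrak l,e)$. Its associated graded algebra is the algebra of functions on the Slodowy slice $S$. For $0\ne v\in\varpi R$, put $\mathcal W_v=\sum_kRv^kF_kW$. This satisfies the hypotheses of §2 with $\eta=v^2$, and it reduces to $\mathcal O(S)$. Let $\mathcal W^\wedge(\mathfrak l,e)$ be the completion of $\mathcal W_{\hbar^{1/2}}$ at $e\in S$. Sections 5–7 prove the following.

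> **Theorem B.** For every label, $A_z\cong\mathcal W^\wedge(\mathfrak l_z,e_z)$ as $R$-algebras.

## 5. The pairs $(\mathfrak l_z,e_z)$, and the case $e_z=0$

Let $S_\hbar(\mathfrak l)\subset U(\mathfrak l)[\hbar]$ be the $\mathbb C[\hbar]$-algebra generated by the elements $\hat a=\hbar a$, $a\in\mathfrak l$. Over $R$, its completion at $0$ is $\mathcal W^\wedge(\mathfrak l,0)$.

**Lemma 5.1.** If $\mathfrak k_z$ is reductive with centre of dimension at most $1$, then $A_z\cong\mathcal W^\wedge(\mathfrak k_z,0)$.

*Proof.* We have $H^2(\mathfrak k_z,Y)=0$ for every finite-dimensional semisimple module $Y$. Let $\mathfrak M$ be the maximal ideal of $A_z$. It is a Lie algebra under $\{\,,\}$, and $\{\mathfrak M^k,\mathfrak M^l\}\subset\mathfrak M^{k+l-1}$.

The quotient $\mathfrak M/\mathfrak M^2$ is a central extension of $\mathfrak k_z$ by $\mathbb C\varpi$, so it splits. The modules $\mathfrak M^k/\mathfrak M^{k+1}=S^k(\mathfrak k_z\oplus\mathbb C)$ are semisimple. Hence the splitting lifts, order by order, to a Lie map $\mathfrak k_z\to\mathfrak M$. The induced map $\mathcal W^\wedge(\mathfrak k_z,0)\to A_z$ is an isomorphism on associated graded algebras. ∎

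**Nonconstant labels.** Let $i$ be the node with $\bar c_i=0$. By (4.1), $\mathfrak k_z$ lies in the parabolic subalgebra containing $\mathfrak b^-$ whose Levi factor $\mathfrak l$ is obtained by deleting $\tau i$. We claim that its image $\mathfrak k'$ in $\mathfrak l$ is all of $\mathfrak l$.

The image contains $\mathfrak g_X$ and $\mathfrak h^\theta$. If $\tau i=i$, then $b_i$ maps to a nonzero multiple of $h_i$. If $\tau i\neq i$, then $\mathfrak k'$ contains $f_i$ and $\theta(f_{\tau i})$. The latter generates $e_i$ under $\mathfrak g_X$, so again $h_i\in\mathfrak k'$.

Put $a_k=h_k-\theta h_k$. Thus $a_i\in\mathfrak k'$. Suppose $a_k\in\mathfrak k'$ and $\alpha_j(a_k)\ne0$, where $j\notin X\cup\{i,\tau i\}$. The three summands of $b_j$ have distinct eigenvalues under $a_k$, and the same holds for $b_{\tau j}$. Hence $f_j,e_j,a_j\in\mathfrak k'$. The restricted Dynkin diagram is connected, so this argument reaches every such $j$. This proves the claim.

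By (F), $\dim\mathfrak l=\dim\mathfrak k_z$, so $\mathfrak k_z\cong\mathfrak l=\mathfrak l_z$. Lemma 5.1 proves Theorem B in this case.

**Constant labels.** From now on all $c_i=1$. The form $\mathcal B=\mathcal B_c$ is then defined over $\mathbb C[[\hbar]]$. Write $\mathcal X=\mathcal X_c$.

Identify $\mathfrak g^*$ with $\mathfrak g$ by the invariant form, and let $t$ be its Casimir tensor. The classical $r$-matrix for the coproduct of [Ko] is $r=\frac12t_{\mathfrak h}+\sum_{\alpha>0}f_\alpha\otimes e_\alpha$, where $(f_\alpha,e_\alpha)=1$. For $\xi=\xi_++\xi_0+\xi_-$, put
$$r_+\xi=\xi_++\tfrac12\xi_0,\qquad r_-\xi=-\xi_--\tfrac12\xi_0 .$$
Then $r(\xi,\xi')=(r_+\xi,\xi')$.

The double is $\mathfrak g\oplus\mathfrak g$, with $\mathfrak g$ embedded diagonally and $\mathfrak g^*$ embedded by $(r_+,r_-)$. Let $G\supset T,N^\pm$ be the adjoint group and its standard subgroups. The group $G^*$ acts on the double through the pairs $(n_+a,n_-a^{-1})$ with $n_\pm\in N^\pm$ and $a\in T$.

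By Drinfeld's theorem [Dr93] there is an equivariant map $x\mapsto\mathfrak L_x$ from $\mathcal X$ to Lagrangian subalgebras of the double. The dimension of $\mathfrak L_x\cap\mathfrak g$ is the corank of the Poisson tensor at $x$. At a zero, $\mathfrak L_x=\mathfrak k_x\oplus\mathfrak k_x^\perp\subset\mathfrak g\oplus\mathfrak g^*$.

The counit is a zero with $\mathfrak k_x=\mathfrak k$. There $\mathfrak L_x=\{(\theta y,y)\}$, because $(\theta y,y)$ lies in $\mathfrak k^\perp\subset\mathfrak g^*$ for $y\in\mathfrak a\oplus\mathfrak u^-$. By equivariance, every $\mathfrak L_x$ is the graph $\{(\gamma_xy,y)\}$ of an automorphism $\gamma_x$, and
$$\{\gamma_x:x\in\mathcal X\}=\{n_+a\,\theta\,a\,n_-\}.\tag{5.1}$$
The point $x$ is a zero exactly when $\dim\mathfrak g^{\gamma_x}=\dim\mathfrak k$.

Put $\gamma_z=\gamma_{x_z}$. It is determined explicitly by (4.1) and the conditions
$$\mathfrak g^{\gamma_z}=\mathfrak k_z,\qquad\gamma_z(r_-\xi)=r_+\xi\quad(\xi\in\mathfrak k_z^\perp).\tag{5.2}$$

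Write $\gamma=\gamma_z=\sigma\exp(-\operatorname{ad}e)$ and $\mathfrak l=\mathfrak g^\sigma$, so that $\mathfrak k_z=\mathfrak l^e$. Since $\mathfrak k_z+\mathfrak b^+=\mathfrak g$, the highest root vector generates $\mathfrak g$ as a $\mathfrak k_z$-module. As $\mathfrak g$ is self-dual, $\dim\mathfrak g^{\mathfrak k_z}\le1$. But $\mathfrak g^{\mathfrak k_z}$ contains $\mathfrak z(\mathfrak l)\oplus\mathbb Ce$. So there are two cases.

- If $e=0$, then $\mathfrak k_z=\mathfrak l$ has centre of dimension at most $1$. Lemma 5.1 proves Theorem B.
- If $e\ne0$, then $\mathfrak z(\mathfrak l)=0$. The Zariski closure of $\langle\sigma\rangle$ has its Lie algebra inside $\mathfrak z(\mathfrak l)$, so **$\sigma$ has finite order**.

Sections 6 and 7 treat the second case.

## 6. A rigidity theorem

Let $\Phi\in(U\mathfrak g^{\otimes3})^{\mathfrak g}[[\hbar]]$ be the KZ associator for $\hbar t/2\pi\mathrm i$. It equals $1$ modulo $\hbar^2$.

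A **quantum disc** is the space $A=\mathbb C[[x_1,\dots,x_n,\hbar]]$ with a continuous, associative, unital, $\mathbb C[[\hbar]]$-bilinear product that is the usual one modulo $\hbar$. Ordered monomials identify completions of $\mathcal B$ and of $S_\hbar(\mathfrak l)$ with quantum discs. We write $A\hat\otimes Y=Y[[x,\hbar]]$ for a vector space $Y$. We put $\mathcal O=A/\hbar A$, with maximal ideal $\mathfrak m$, and $V=(\mathfrak m/\mathfrak m^2)^*$.

A **coaction** on $A$ is a continuous algebra map $\delta:A\to A\hat\otimes U\mathfrak g$ together with an element $\Psi\in A\hat\otimes U\mathfrak g^{\otimes2}$. Both are counital, and $\delta(a)\equiv a\otimes1$ and $\Psi\equiv1$ modulo $\hbar$. They satisfy
$$(1\otimes\Delta)\delta(a)\,\Psi=\Psi\,(\delta\otimes1)\delta(a),\qquad\Phi_{1,2,3}\Psi_{0,12,3}\Psi_{0,1,2}=\Psi_{0,1,23}\Psi_{01,2,3}.\tag{6.1}$$

Divide $[a,a']$, $\delta(a)-a\otimes1$ and $\Psi_{0,1,2}-\Psi_{0,2,1}$ by $\hbar$, and evaluate at the origin. As Step 1 below shows, this gives
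$$\pi_0\in\wedge^2V,\qquad\mu:V^*\to\mathfrak g,\qquad\varrho\in\wedge^2\mathfrak g.$$
Put $\mathfrak s=\mu(\ker\pi_0)$. For $\xi,\xi'\in\mathfrak s^\perp$, choose $a\in V^*$ with $\pi_0(a,\cdot)=\xi\circ\mu$, and set
$$\bar\omega(\xi,\xi')=(\varrho+\tfrac12t)(\xi,\xi')-\xi'(\mu a).$$
This does not depend on the choice of $a$. We call $(\mathfrak s,\bar\omega)$ the **symbol**. The coaction is **nondegenerate** if $\mu$ is injective on $\ker\pi_0$ and $\bar\omega$ is nondegenerate.

We use Drinfeld's theorem [Dr90; Ka, Ch. XIX] in the following form. There are an isomorphism $U_\hbar(\mathfrak g)\cong U\mathfrak g[[\hbar]]$, equal to the identity modulo $\hbar$, and a counital twist $J\equiv1$ modulo $\hbar$, such that
$$J\,\Delta_\hbar(\cdot)=\Delta(\cdot)\,J,\qquad\Phi J_{12,3}J_{1,2}=J_{1,23}J_{2,3},\qquad J-J_{21}\equiv\hbar\varrho_0\pmod{\hbar^2}.\tag{6.2}$$
Here $\varrho_0=r-\frac12t$.

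> **Theorem 6.1.** Suppose two quantum discs in the same number of variables carry nondegenerate coactions with the same symbol. Then they are isomorphic as $\mathbb C[[\hbar]]$-algebras.

The proof adapts the Darboux–Moser argument, and the standard uniqueness argument for star products, to quasi-Poisson manifolds.

*Proof.* **Step 1: an equivariant product.** Let $\mathcal F=(U\mathfrak g)^*$ be the algebra of functions on the formal group $\hat G$. Let $U\mathfrak g$ act on it by left-invariant operators. Let $\rho$ be the commuting action of $\mathfrak g$ by left translations.

Put $P=\operatorname{Spf}\mathcal O\times\hat G$. On $A\hat\otimes\mathcal F=\mathcal O(P)[[\hbar]]$ define
$$u*(a\otimes f)=\operatorname{mult}\big(\Psi\cdot(\delta(a)u\otimes f)\big),$$
where $\operatorname{mult}$ multiplies the $\mathcal F$-factors. This product $m$ is continuous and $\rho$-invariant. It is the usual product modulo $\hbar$. Its subalgebra of $\rho$-invariants is $A^{\mathrm{op}}$.

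For $u'=a'\otimes f'$ and $u''=a''\otimes f''$, put $Y=\big((\delta\otimes1)\delta(a'')\cdot(\delta(a')u\otimes f')\big)\otimes f''$. Using the first identity in (6.1), we get
$$(u*u')*u''=\operatorname{mult}(\Psi_{0,12,3}\Psi_{0,1,2}Y),\qquad u*(u'*u'')=\operatorname{mult}(\Psi_{0,1,23}\Psi_{01,2,3}Y).$$
Since $\Phi$ is invariant, $\operatorname{mult}\circ\,\Phi=\operatorname{mult}\circ\,\Phi'$. Here $\Phi'$ is $\rho$ applied to the antipode of $\Phi$ in each factor. Hence
$$m(1\otimes m)=m(m\otimes1)\Phi'.\tag{6.3}$$

The product is associative modulo $\hbar^2$, so the first-order term of its commutator is an invariant bivector field $\pi$. At the origin, $\omega=\pi+\frac12t$ is the following form on $V^*\oplus\mathfrak g^*$:
$$\omega(a+\xi,a'+\xi')=-\pi_0(a,a')+\xi(\mu a')-\xi'(\mu a)+(\varrho+\tfrac12t)(\xi,\xi').$$

The Jacobiator of a commutator is the alternation of the associator. So by (6.3), $[\pi,\pi]$ is $\rho$ of a trivector that depends only on $\Phi$. The example $A=\mathbb C[[\hbar]]$, $\Psi=J$ shows that
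$$[\pi,\pi]=-\rho([\varrho_0,\varrho_0]).\tag{6.4}$$
Thus $P$ is a quasi-Poisson $\mathfrak g$-manifold.

Let $m'$ and $\pi'$ come from the second disc. It suffices to find an equivariant isomorphism between $m$ and $m'$.

**Step 2: linear algebra.** Choose a complement $\mathfrak v$ to $\ker\pi_0$ in $V^*$. The form $\omega$ is symplectic on $\mathfrak v$, and the left and right orthogonals of $\mathfrak v$ coincide. This orthogonal is an extension of $\mathfrak g^*$ by $\ker\pi_0\cong\mathfrak s$.

Choose a splitting of the extension. On it, $\omega$ consists of the canonical skew pairing between $\mathfrak s$ and $\mathfrak g^*$, together with a tensor in $\frac12t+\wedge^2\mathfrak g$. That tensor restricts to $\bar\omega$ on $\mathfrak s^\perp$. Changing the splitting changes it by an arbitrary element of $\mathfrak s\wedge\mathfrak g$.

Hence $\omega$ is nondegenerate. Moreover, $n$ and the symbol determine it up to an isomorphism over $\mathfrak g^*$. Every such isomorphism comes from an equivariant map $(x,g)\mapsto(\varphi x,\,g\exp(\varphi'x))$ with $\varphi,\varphi'$ linear. So we may assume that $P'=P$ and that $\pi'=\pi$ at the origin.

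**Step 3: cohomology.** Write $t=\sum e^a\otimes e_a$. By [LS, Thm. 1], the operator
$$d=[\pi,\cdot]+\tfrac12\textstyle\sum_a\rho(e^a)\wedge[\rho(e_a),\cdot]$$
on polyvector fields has square zero. Indeed, its two terms anticommute, and their squares cancel by (6.4) and the Yang–Baxter equation for $r$.

There is therefore an equivariant, $\mathcal O(P)$-linear map of differential graded algebras from the de Rham complex of $P$ to the polyvector fields. It is an isomorphism because $\omega$ is nondegenerate. Let $\mathfrak X^\bullet$ denote the invariant polyvector fields. On them $d=[\pi,\cdot]$, and we obtain an $\mathcal O$-linear isomorphism
$$(\mathfrak X^\bullet,d)\cong(\Omega^\bullet_{\mathcal O}\otimes\wedge^\bullet\mathfrak g^*,\ d_{\mathrm{dR}}+d_{\mathrm{CE}}).$$

So $H^2(\mathfrak X^\bullet)=H^2(\mathfrak g)=0$. The Poincaré homotopy also gives an operator $H:\mathfrak m^k\mathfrak X\to\mathfrak m^{k+1}\mathfrak X$ with $dH+Hd=1$ on $\mathfrak m\mathfrak X$.

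**Step 4: matching the bivectors.** Suppose $\beta=\pi'-\pi\in\mathfrak m^k\mathfrak X$ with $k\ge1$. By (6.4), $d\beta=-\frac12[\beta,\beta]\in\mathfrak m^{2k-1}\mathfrak X$. So $\zeta=H\beta\in\mathfrak m^{k+1}\mathfrak X$ satisfies $\beta-d\zeta\in\mathfrak m^{2k}\mathfrak X$.

Applying $\exp(\pm\zeta)$ to $\pi'$, with the appropriate sign, makes $\pi'\equiv\pi$ modulo $\mathfrak m^{2k}$. The iteration converges, so we may assume $\pi'=\pi$.

**Step 5: matching the products.** The invariant continuous Hochschild cochains of $\mathcal O(P)$ form the complex $\mathcal O\hat\otimes U(V\oplus\mathfrak g)^{\otimes\bullet}$, with the $\mathcal O$-linear cobar differential. Here $V$ is abelian. The cohomology is $\mathcal O\otimes\wedge^\bullet(V\oplus\mathfrak g)=\mathfrak X^\bullet$ [Ka, §XVIII.5].

Suppose $m'=m+\hbar^kC+O(\hbar^{k+1})$ with $k\geq 1$. By (6.3), $C$ is a Hochschild cocycle. So its skew part is a bivector $\beta\in\mathfrak X^2$.

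If $k=1$, then $\beta=0$ by Step 4. If $k\ge2$, the two Jacobiators agree modulo $\hbar^{k+2}$, by (6.3). Their terms of order $k+1$ give $[\pi,\beta]=0$. By Step 3, $\beta=d\zeta$ for an invariant vector field $\zeta$. Transforming $m'$ by the exponential of a suitable multiple of $\hbar^{k-1}\zeta$ removes $\beta$, and does not change the lower orders.

Now $C$ is the coboundary of an invariant continuous operator $D$. Transforming by $1\pm\hbar^kD$ removes $C$. The iteration converges $\hbar$-adically. Restricting the resulting isomorphism to $\rho$-invariants proves the theorem. ∎

## 7. Proof of Theorem B for $e\neq0$

Keep $\gamma=\sigma\exp(-\operatorname{ad}e)$ from §5. On $(\mathfrak g^\gamma)^\perp=(\gamma-1)\mathfrak g$, define
$$\bar\omega_\gamma\big((\gamma-1)y,\ \xi'\big)=(\gamma y,\xi').$$
This form is well defined. It is nondegenerate, because $\gamma y\in\mathfrak g^\gamma$ implies $(\gamma-1)y=0$. We construct two coactions with symbol $(\mathfrak g^\gamma,\bar\omega_\gamma)$.

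### 7.1. The coideal side

Let $x=x_z$. The coproduct and Drinfeld's isomorphism give a map $\delta:\mathcal B\to\mathcal B\otimes U\mathfrak g[[\hbar]]$. Each $u\in\mathcal U$ is congruent to $\varepsilon(u)$ modulo $\hbar U_\hbar(\mathfrak g)$. So $\delta(b)\equiv b\otimes1$ modulo $\hbar$, and $\delta$ extends continuously to $\mathcal B_x^\wedge$.

By (6.2), $(\delta,1\otimes J)$ is a coaction. It has $\pi_0=0$, $\mu=\mu_x$ and $\varrho+\frac12t=r$. For $\xi\in\mathfrak k_z^\perp$, put $y=r_-\xi$. By (5.2), $\xi=(\gamma-1)y$ and $r(\xi,\xi')=(\gamma y,\xi')$. So the coaction is nondegenerate, with the required symbol.

Let $\mathbb A$ be the formal Weyl algebra in $\dim\mathfrak l-\dim\mathfrak l^e$ variables, with canonical commutators equal to $\hbar$. Extend the coaction trivially to $\mathcal B_x^\wedge\hat\otimes\mathbb A$. The symbol does not change, and this disc has $\dim\mathfrak l$ variables.

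### 7.2. The enveloping algebra side

Write $t=\sum_{0<\nu\le1}t^\nu$, where $\sigma$ acts on the first leg of $t^\nu$ by $\exp(2\pi\mathrm i\nu)$. Then $t^1$ is the Casimir tensor of $\mathfrak l$; let $C\in U\mathfrak l$ be its Casimir element.

In $U\mathfrak l\otimes U\mathfrak g^{\otimes2}$, with legs numbered $0,1,2$, put $\Omega=t^1_{01}+\frac12C_1$. With $\hbar'=\hbar/2\pi\mathrm i$, consider the twisted KZ equation
$$\frac{dY}{dw}=\hbar'\big(\Omega+X(w)\big)Y,\qquad X(w)=\sum_\nu\frac{\exp(\nu w)}{\exp(w)-1}\,t^\nu_{12},\qquad w<0.$$
Let $Y_0$ and $Y_1$ be the solutions with $Y_0\sim\exp(\hbar'w\Omega)$ as $w\to-\infty$ and $Y_1\sim(-w)^{\hbar't_{12}}$ as $w\to0$.

Enriquez and Etingof [EE] proved that $\Psi=Y_1^{-1}Y_0$ is $\mathfrak l$-invariant and satisfies (6.1), with $\delta$ the coproduct of $U\mathfrak l$; see also [En]. On $S_\hbar(\mathfrak l)$ this coproduct reads $\delta(\hat a)=\hat a\otimes1+\hbar\otimes a$.

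**Lemma 7.1.** The pair $(\delta,\Psi)$ induces a nondegenerate coaction on $S_\hbar(\mathfrak l)^\wedge_e$, with symbol $(\mathfrak g^\gamma,\bar\omega_\gamma)$.

*Proof.* The element $\Psi$ is the regularized ordered exponential of $\hbar'\exp(-w\operatorname{ad}\hbar'\Omega)X(w)$.

Let $F_n$ be the PBW filtration of $U\mathfrak g^{\otimes2}$. The space $\sum_{n\ge1}\hbar^nS_\hbar(\mathfrak l)\otimes F_{n+1}$ contains $\hbar t^\nu_{12}$ and is stable under $\operatorname{ad}(\hbar\Omega)$. Identify $S_\hbar(\mathfrak l)$ with $S(\mathfrak l)[\hbar]$ by symmetrization. We obtain
$$\Psi=1+\sum_{n\ge1}\hbar^n\psi_n,\qquad\psi_n\in\big(S(\mathfrak l)^\wedge_0\otimes F_{2n}\big)^{\mathfrak l}.$$

We must pass from the point $0$ to the point $e$. Let $\mathcal I\subset S(\mathfrak l)$ be the ideal generated by the invariants of positive degree. The covariants $(S(\mathfrak l)\otimes F_{2n})^{\mathfrak l}$ form a finitely generated module over $S(\mathfrak l)^{\mathfrak l}$. So each $\psi_n$ converges $\mathcal I$-adically.

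The $\mathcal I$-adic completion embeds in $S(\mathfrak l)^\wedge_0$, because $\mathcal I$ is graded. It maps to $S(\mathfrak l)^\wedge_e$, because $e$ is nilpotent. In each order of $\hbar$, the product and $\delta$ are given by differential operators with polynomial coefficients. So (6.1) holds in the $\mathcal I$-adic completion, and hence at $e$.

We now compute the symbol. Modulo $\hbar$, at the point $\lambda\in\mathfrak l^*=\mathfrak l$, the operator $\operatorname{ad}(\hbar\Omega)$ acts as $\operatorname{ad}\lambda$ on leg $1$. Integrating gives
$$\psi_1(\lambda)=\frac1{2\pi\mathrm i}\sum_\nu\Big(\Big[\frac{\Gamma'}{\Gamma}\Big(\nu-\frac{\operatorname{ad}\lambda}{2\pi\mathrm i}\Big)-\frac{\Gamma'}{\Gamma}(1)\Big]\otimes1\Big)t^\nu .$$
By the reflection formula for $\Gamma$, at $\lambda=e$ we have $\varrho(\xi,\xi')=(\Xi\xi,\xi')$, where
$$\Xi=\frac12\,\frac{\gamma+1}{\gamma-1}\ \text{ on }\mathfrak l^\perp,\qquad\Xi=\Big(\frac1w-\frac12\coth\frac w2\Big)\Big|_{w=\operatorname{ad}e}\ \text{ on }\mathfrak l .$$

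Here $V^*=\mathfrak l$, the map $\mu$ is the inclusion, and $\pi_0(a,\cdot)=([e,a],\cdot)$. So $\mathfrak s=\mathfrak l^e=\mathfrak g^\gamma$.

Let $\xi=(\gamma-1)y$. If $y\in\mathfrak l^\perp$, take $a=0$. If $y\in\mathfrak l$, take $a=\frac{\exp(-w)-1}{w}\big|_{w=\operatorname{ad}e}\,y$. In both cases $(\Xi+\frac12)\xi-a=\gamma y$. Hence $\bar\omega=\bar\omega_\gamma$. ∎

### 7.3. Cancelling the Weyl algebra

Theorem 6.1 gives $\mathcal B_x^\wedge\hat\otimes\mathbb A\cong S_\hbar(\mathfrak l)^\wedge_e$. Losev's decomposition theorem [Lo10, Lo11] states that, over $\mathbb C[[\hbar^{1/2}]]$,
$$S_\hbar(\mathfrak l)^\wedge_e\cong\mathcal W^\wedge(\mathfrak l,e)\hat\otimes\mathbb A .$$
It remains to cancel $\mathbb A$. This is the uniqueness of quantum slices, also due to Losev. We recall the argument.

Call the common algebra $D$, with maximal ideal $\mathfrak M$. The two Weyl factors give maps $\iota,\iota':Y\to\mathfrak M$ from a symplectic space $Y$. Their centralizers are $A_z$ and $\mathcal W^\wedge(\mathfrak l,e)$. It suffices to find an automorphism of $D$ carrying $\iota$ to $\iota'$.

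Both images are complementary to the kernel of the form $\{\,,\}$ on $\mathfrak M/\mathfrak M^2$. After a symplectic change of $Y$, the difference $\nu=\iota'-\iota$ therefore takes values in $(\mathfrak M\cap A_z)+\mathfrak M^2$.

Suppose $\nu$ takes values in $\mathfrak M^k$. Then
$$\{\iota y,\nu y'\}-\{\iota y',\nu y\}=-\{\nu y,\nu y'\}\in\mathfrak M^k.$$
The operators $\{\iota y,\cdot\}$ are partial derivatives. By the Poincaré lemma there is $\zeta\in\mathfrak M^{k+1}$ with $\{\zeta,\iota y\}\equiv\nu y$ modulo $\mathfrak M^{k+1}$. For $k=1$ we take $\zeta\in\iota(Y)(\mathfrak M\cap A_z)$.

The derivation $\{\zeta,\cdot\}$ preserves $\mathfrak M$ and is nilpotent on $\mathfrak M/\mathfrak M^2$. Its exponential carries $\iota$ to $\iota'$ modulo $\mathfrak M^{k+1}$. The iteration converges. This proves Theorem B. ∎

## 8. Proof of Theorem A

By Proposition 4.4, Lemma 2.1(c) and Theorem B, $\operatorname{Rep}_zB$ is identified with the category of $\mathcal W_{\hbar^{1/2}}$-modules supported at $e$. Part 2 therefore follows from the next lemma.

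**Lemma 8.1.** These modules form the category $\operatorname{Rep}^\circ W$. If $e$ is an isolated zero of $S$, they form all of $\operatorname{Rep}W$.

*Proof.* By Lemma 2.1(a), it suffices to consider a simple module $M$. Let $\lambda$ be its infinitesimal character.

A homogeneous invariant polynomial $p$ on $\mathfrak l$ gives, via the Harish-Chandra isomorphism, a central element of $\mathcal W_v$. It reduces to $p|_S$ and acts on $M$ by $p(v^2\lambda)$. Suppose $M$ is supported at $y$ over $\mathcal W_v$. It follows that $y$ is nilpotent if and only if $|v^2\lambda|<1$. In particular, modules supported at $e$ over $\mathcal W_{\hbar^{1/2}}$ lie in $\operatorname{Rep}^\circ W$.

Now suppose $M$ is not supported at $e$ over $\mathcal W_{\hbar^{1/2}}$. Choose $v$ with $|v|=\min_w|\operatorname{tr}w|^{-1/\deg w}$. Here $w$ runs over the nonempty words of length at most $2^{\dim M}$ in PBW generators of $W$, and $\deg$ is the Kazhdan degree. By Lemma 2.1, $|v^2|\le|\hbar|$, and over $\mathcal W_v$ the module $M$ is supported at a zero $y\ne e$.

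The Kazhdan action preserves the set of zeros and contracts $y$ to $e$. So $e$ is not an isolated zero.

If moreover $|\hbar\lambda|<1$, then $y$ is nilpotent. Its Kazhdan orbit is then a curve in the intersection of $S$ with its adjoint orbit. The components of that intersection are symplectic leaves [GG]. This contradicts the fact that $y$ is a zero. ∎

In the situation of part 3 there are no free nodes, so there are finitely many labels, all constant. At any zero of $\mathcal X$, condition (Z1) holds by the $U_q(\mathfrak{sl}_2)$-relations, and (Z2) holds by Lemma 4.2. So $\mathcal X$ has finitely many zeros.

Theorem B reduces to a Poisson isomorphism between the formal neighbourhoods of $x_z$ and $e$. Hence $e$ is an isolated zero of $S$, and Lemma 8.1 completes the proof of Theorem A. ∎

## 9. The list of pairs $(\mathfrak l_z,e_z)$

Theorems A and B do not depend on this section. Let $\mathsf B=TN^+$.

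**Lemma 9.1.** The $G$-conjugacy classes of the $\gamma_z$ are exactly the classes in $G\theta$ that meet $\mathsf B\theta\mathsf B$ and have dimension $\dim\mathfrak g-\dim\mathfrak k$.

*Proof.* By (5.1), $\gamma_z\theta^{-1}$ lies in the standard parabolic subgroup attached to $X$. It centralizes $\mathfrak g_X$, so it lies in $\mathsf B$. The dimension is given by (5.2).

Conversely, a class meeting $\mathsf B\theta\mathsf B$ meets $\mathsf B\theta$. Every element of $T$ has the form $a\theta(a)\cdot a'\theta(a')^{-1}$. So after conjugating by $T$, the class meets the set (5.1). The dimension condition says that the corresponding point is a zero. As in §8, its values form a constant label. ∎

**Inner $\theta$.** Here $\theta$ represents the Weyl group element $w=\Theta$, and $\dim\mathfrak g-\dim\mathfrak k=\ell(w)+\operatorname{rk}(1-w)$. By [CCC, Thms. 5 and 25], the classes in Lemma 9.1 are precisely the spherical classes whose dense Bruhat cell is $\mathsf Bw\mathsf B$. The spherical classes and their cells are listed in [CCC, Co]. Those lists give the pairs stated in §1.3 for inner $\theta$.

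**Counting labels.** Suppose there is no free node. By (4.1), conjugation by $T$ removes $\kappa$ and changes the signs of the $s_i$ arbitrarily. So the class of $\gamma_z$ depends only on the support of $s$. Empty support gives the class of $\theta$. By (Z2), the only other possible support is $I_{ns}$, except in type FI, where the long simple roots also occur. This gives the counts in the table.

For that last support, the $b_i$ at the short nodes generate a principal $\mathfrak{sl}_2$ in $\tilde A_2$, of Dynkin index $8$. The subalgebra $\mathfrak{so}_9\subset F_4$ contains no $\mathfrak{sl}_2$ of that index. So this support gives $A_1+\tilde A_1$.

**Outer $\theta$.** The types with $I_{ns}\ne\emptyset$ are AI, DI with $a,b$ odd, and EI. In the first two it suffices, by Lemma 9.1 and the count above, to exhibit one suitable class different from that of $\theta$.

*Type AI.* Let $g$ be the upper triangular matrix with $1$ on the diagonal and $2$ above it. Take $\gamma=\operatorname{Ad}(g)\theta$. The symmetric part of the bilinear form $g$ has rank one.

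For even $n$, the skew part is nondegenerate and $g$ differs from it by a symplectic transvection. This gives $(\mathfrak{sp}_n,\text{minimal})$. For odd $n$, the form is the orthogonal sum of a symplectic form and a line. This gives $(\mathfrak{sp}_{n-1},0)$. In both cases $\dim\mathfrak g^\gamma=\binom n2$.

*Type DI.* Choose isotropic vectors $v_{\pm1},\dots,v_{\pm a}$ in hyperbolic pairs, with $(v_i,v_{-j})=\delta_{ij}$. Put $u_i=v_i+v_{-i}+2\sum_{j<i}v_j$, so that $(u_i,u_j)=2$ for all $i,j$. Let $g$ be the product of the reflections in $u_1,\dots,u_a$.

The matrix $(v_k,gv_i)$ is triangular with diagonal entries $-1$. Also $g$ is the identity on the orthogonal complement of the $v_{\pm i}$. Hence $g\in\mathsf B\theta\mathsf B$.

The image of $g-1$ is the span of the $u_i$. The element $g$ fixes the radical of this span, which has dimension $a-1$, and acts by $-1$ on the quotient. So $g$ is a reflection times a commuting unipotent element of type $(2^{a-1},1^{b-a+1})$ in $SO_{a+b-1}$. Its class has dimension $(a+b-1)+(a-1)(b-1)=ab$, as required.

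*Type EI.* Let $s\ne0$. The automorphism $\gamma_z$ maps $\mathfrak b^-$ to $\mathfrak b^+$. If it were an involution, it would preserve $\mathfrak h$ and so lie in $T\theta$. It could then not fix the $b_i$. So $\gamma_z$ is not an involution.

By the diagram $E_6^{(2)}$, a semisimple outer automorphism with fixed subalgebra of dimension at least $36$ is an involution, with fixed subalgebra $C_4$ or $F_4$. Since $\dim\mathfrak l^e=36$, the first case would force $e=0$ and make $\gamma_z$ an involution. So $\mathfrak l=F_4$, and $e$ lies in the $16$-dimensional orbit $A_1$. ∎
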